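\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\tw}{\mathbf{tw}}
\newcommand{\an}{\mathbf{an}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\polylog}{\operatorname{polylog}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}
\title{A Near-Optimal Bound for the Graph Minors Weak Structure Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The weak structure theorem of Robertson and Seymour says that a graph excluding an $h$-vertex graph $H$ as a minor has small treewidth, or contains a flat wall of height $k$ after a few vertices are deleted. Giannopoulou and Thilikos proved it with the optimal number of deleted vertices and a treewidth bound $f(h)\cdot k$, for an unspecified function $f$. We keep their conclusion and show that (i) the bound can be taken to be $h^2(h+k)\polylog(hk)$, which is optimal up to the polylogarithmic factor once $k$ exceeds a constant multiple of $h$, and (ii) one can take $f(h)=h^3\polylog h$. Our main tool also shows that treewidth $r^2\polylog r$ forces an $(r\times r)$-grid minor, which is again optimal up to the polylogarithmic factor.
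\end{abstract}

\section{Introduction}

The \emph{weak structure theorem}, or flat wall theorem, of Robertson and Seymour~\cite{RS} is the basis of the irrelevant vertex technique. It provides a function $f$ such that, for every $h$-vertex graph $H$, every graph $G$ and every $k$, one of the following holds:
\begin{enumerate}
\item $H$ is a minor of $G$,
\item $G$ has treewidth at most $f(h,k)$, or
\item after a few vertices (\emph{apices}) are deleted, $G$ contains a wall of height $k$ whose interior is planar up to separations of order three.
\end{enumerate}
Giannopoulou and Thilikos~\cite{GT} proved that $f$ can be linear in $k$, with at most $\an(H)-1$ apices. Here $\an(H)$ is the least number of vertices whose deletion makes $H$ planar. They also bounded by $f$ the treewidth of the pieces behind the small separations. They gave no estimate of the dependence on $h$.

Explicit bounds came later~\cite{KTW,Chu,SST}; see also~\cite{GPW} for the case $\an(H)=1$. Chuzhoy~\cite{Chu} showed that a wall of height $O(h(h+k))$ yields a $K_h$-minor or a flat wall of height $k$ with $h-5$ apices. Gorsky, Stamoulis, Thilikos and Wiederrecht~\cite{GSTW} showed that treewidth $O(h^2r+h^{2304})$ yields a $K_h$-minor or a wall of height $r$. Together these give the threshold $O(h^3k+h^{2304})$ for $H=K_h$, the best bound linear in $k$ that we know of. Hajiaghayi's grid theorem~\cite{Haj} gives $(h(h+k))^6\polylog(hk)$ instead.

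In this paper we prove the full statement of~\cite{GT}, for every $H$, with
\[
f(h,k)=\min\bigl\{h^2(h+k)\polylog(hk),\ \ h^3\polylog h\cdot k\bigr\}.
\]
We also show that $f(h,k)=\Omega(h^2k)$ is necessary when $k$ is at least a constant multiple of $h$. Two gaps remain. For $k<h$ we do not know whether $h^2k\polylog h$ suffices. Among bounds that are exactly linear in $k$, the best coefficient lies between $h^2$ and $h^3\polylog h$. In particular, for $H=K_h$ and $\log k$ larger than a fixed power of $h$, we do not improve on the combination of~\cite{Chu} and~\cite{GSTW}.

Our proof does not pass through one large wall. It shows that large treewidth gives many grids of a common size that can be joined in any prescribed pattern (Theorem~\ref{th:patch}). As a consequence, treewidth $r^2\polylog r$ forces an $(r\times r)$-grid minor. The exponent was previously lowered to $98$ in~\cite{CC}, to $9$ in~\cite{CT} and to $6$ in~\cite{Haj}. Robertson, Seymour and Thomas~\cite{RST} proved the lower bound $\Omega(r^2\log r)$ and suggested that it is close to the truth; a cubic lower bound was conjectured in~\cite{DHK}.

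The idea is to apply the theorem of~\cite{GSTW} only to cliques of polylogarithmic order, where its large exponent is harmless. At each scale, a well-linked piece of the graph contains either a grid of nearly that scale or a small clique minor. At a scale where only cliques occur, they let paths cross, and any pairing can be routed. One scale lower, there are grids to be joined.

Several techniques are borrowed. These are the contraction of well-linked clusters~\cite{And,CC}, the random splitting of Rao and Zhou~\cite{RZ}, the sliding of separations~\cite{DJGT,LS}, and Chuzhoy's chain of walls~\cite{Chu}. Lemma~\ref{lem:net} uses the routing of~\cite{VB}, and Lemma~\ref{lem:exp} is a variant of an argument in~\cite{AST,KN}.

Section~\ref{sec:prel} lists the results we use, and Section~\ref{sec:stat} states ours. Section~\ref{sec:aux} proves Theorem~\ref{th:patch} and the grid theorem. The main result is proved in Section~\ref{sec:main} and the lower bound in Section~\ref{sec:low}.

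\section{Preliminaries}\label{sec:prel}

Logarithms are binary, and all constants, including those hidden by $O$ and $\Omega$, are absolute. We omit rounding where it is immaterial. The treewidth of $G$ is $\tw(G)$. A \emph{model} of $F$ in $G$ consists of disjoint connected \emph{branch sets}, one for each vertex of $F$, with an edge between two of them whenever their vertices are adjacent. If a subcubic graph is a minor of $G$, then $G$ contains a subdivision of it.

We write $e(X,Y)$ for the number of edges between disjoint sets $X$ and $Y$. The \emph{boundary edges} of $X$ are those with exactly one end in $X$, and $\delta(X)$ is their number.

\begin{proposition}[\cite{CCs}, with the well-linked sets of~\cite{Reed}]\label{p:spars}
There is a constant $c$ such that, for large $\theta$, every graph of treewidth at least $\theta\log^c\theta$ has a subcubic minor with at most $\theta^5$ vertices that contains a set $S_0$ of $\theta$ vertices satisfying
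\begin{equation}\label{eq:wl}
\delta(X)\ge\min\{|S_0\cap X|,|S_0\setminus X|\}\quad\text{for every vertex set }X.
\end{equation}
\end{proposition}

\begin{proposition}[\cite{GSTW}]\label{p:rats}
A graph with no $K_\sigma$-minor and no $(r\times r)$-grid minor has treewidth $O(\sigma^2r+\sigma^{2304})$.
\end{proposition}

\begin{proposition}[{\cite[Section 5]{RS}}]\label{p:link}
Let $Z\subseteq V(G)$, and fix a model of $K_\sigma$ with $\sigma\ge2|Z|$. Suppose that no separation $(X,Y)$ of order less than $|Z|$ has $Z\subseteq X$ and a branch set in $Y\setminus X$. Then for every partition of $Z$ there are disjoint connected subgraphs, one containing each part.
\end{proposition}

\begin{proposition}[confluent flows~\cite{CKL}]\label{p:conf}
In an $n$-vertex graph, let some vertices be sinks and let the others have positive demands. Suppose a flow sends all demands to the sinks, with at most $b$ units visiting each vertex. Then the vertices can be partitioned into connected sets, each with exactly one sink and total demand at most $(1+\ln n)b$.
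\end{proposition}

\begin{proposition}[cut-matching game~\cite{KRV}]\label{p:krv}
Let $N$ be even. In each round one player splits $N$ points into halves, and the other answers with a perfect matching between the halves. The first player can ensure that after $O(\log^2N)$ rounds the union of the matchings has edge expansion $\Omega(1)$.
\end{proposition}

We also use two classical bounds. Average degree $Ch\sqrt{\log h}$, for a suitable constant $C$, forces a $K_h$-minor~\cite{Tho}. A connected edge-weighted graph on $n$ vertices has $n^{O(j)}$ cuts of weight at most $j$ times the minimum~\cite{KS}.

\section{Statement of the main result}\label{sec:stat}

\paragraph{Walls.} Take the grid with $k+1$ rows and $2k+2$ columns. Delete the edges $\{(x,y),(x,y+1)\}$ with $x+y$ odd, and then the vertices of degree one. A \emph{wall of height $k$} is a subdivision of the resulting graph. It is the union of $k+1$ disjoint horizontal paths, its \emph{rows}, and $k+1$ disjoint vertical paths, its \emph{columns}. Its \emph{perimeter} is its outer cycle, and its \emph{corners} are the ends of its first and last rows. Rectangular walls are defined in the same way. A \emph{subwall} is formed by consecutive rows and columns.

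\paragraph{Compasses and rural divisions.} Let $W$ be a wall in $G$ with perimeter $P$. Its \emph{compass} $K$ is induced by $P$ and the component of $G\setminus P$ that contains $W\setminus P$. A \emph{cross} is a pair of disjoint paths joining the two pairs of opposite corners. The wall is \emph{flat} if $K$ contains no cross.

For a subgraph $D$ of $K$, let $\partial D$ consist of its vertices that are corners or are incident with an edge of $K$ outside $D$. A \emph{rural division} is a family of subgraphs, called \emph{flaps}, whose edge sets partition $E(K)$ and which satisfy the following.
\begin{enumerate}
\item Distinct flaps have distinct sets $\partial D$ and meet only in these sets.
\item Each flap has $|\partial D|\le3$. Any two vertices of $\partial D$ are joined in $D$ by a path with no inner vertex in $\partial D$, and $K$ has $|\partial D|$ disjoint paths from $\partial D$ to the corners.
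\item The hypergraph of the sets $\partial D$ can be drawn in a disc with the corners on its boundary, in order.
\end{enumerate}
A flap is \emph{internal} if it avoids $P$. The next facts are standard consequences of the two paths theorem.

\begin{proposition}[\cite{RS}; see also {\cite[Section 3]{KKR}}]\label{p:flat}
The compass of a flat wall $W$ has a rural division. Every subwall $W'$ that avoids the perimeter of $W$ is flat, and its compass meets $W$ only in $W'$.
\end{proposition}

\begin{theorem}\label{th:main}
There is a constant $c$ with the following property. Let $H$ be a graph with $h\ge3$ vertices, let $k\ge3$, and put
\[
f(h,k)=\min\{h^2(h+k)\log^c(hk),\ h^3\log^ch\cdot k\}.
\]
For every graph $G$, one of the following holds:
\begin{enumerate}
\item $H$ is a minor of $G$,
\item $\tw(G)\le f(h,k)$,
\item for some $A\subseteq V(G)$ with $|A|\le\an(H)-1$, the graph $G\setminus A$ contains a flat wall of height $k$ whose compass has a rural division with all internal flaps of treewidth at most $f(h,k)$.
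\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:low}
There is a constant $C$ such that, for $h\ge C$ and $k\ge Ch$, some $K_h$-minor-free graph $G$ has treewidth $\Omega(h^2k)$ and no flat wall of height $k$ in $G\setminus A$ for any set $A$ of at most $h$ vertices.
\end{theorem}

To form a \emph{$(g,m)$-patchwork}, take at most $m$ disjoint pieces, each a $(g\times g)$-grid or a single vertex. Call the single vertices and the vertices in the first columns of the grids \emph{roots}, and add at most $m$ edges between roots.

\begin{theorem}\label{th:patch}
There is a constant $c$ such that, if $w\ge2$ and $\tw(G)\ge w(\log2w)^c$, then either $G$ has a $(w\times w)$-grid minor, or for some $g\in\{1,\dots,w\}$ it contains every $(g,w/g)$-patchwork as a minor.
\end{theorem}

\begin{corollary}\label{cor:grid}
There is a constant $c$ such that, for $r\ge2$, every graph of treewidth at least $r^2(\log2r)^c$ has an $(r\times r)$-grid minor.
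\end{corollary}

\section{Some auxiliary lemmata}\label{sec:aux}

\subsection{Networks, expanders and rooted grids}

\begin{lemma}\label{lem:net}
For $t\ge2$ there is a connected subcubic graph $N_t$ with $O(t\log^3t)$ vertices and $t$ \emph{terminals} of degree one that has the following property. After any set $A$ is deleted from a subdivision of $N_t$, we can discard $O(|A|\log t)$ terminals so that every subcubic graph on the other terminals has a model with each terminal in its own branch set.
\end{lemma}

\begin{proof}
Assign the terminals to distinct nodes of the hypercube of dimension $d=\lceil\log t\rceil$. Replace each node by $Cd$ copies, with $C$ a large constant. Join the copies of adjacent nodes completely, and join each terminal to the copies of its node. Expand the vertices into trees to obtain $N_t$. Every vertex of a subdivision then belongs to one node, an inner vertex of an edge going with one of its ends. A node is \emph{faulty} if a vertex of $A$ belongs to it.

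Route between two nodes by correcting coordinates from left to right. If every node sends a path to a uniformly random node, then by symmetry each node lies on at most $d+1$ paths in expectation. Discard the terminals whose random path meets a faulty node with probability more than $1/4$. There are at most $4(d+1)|A|$ of them.

For each required edge, independently, join its two ends to a common random node, conditioned on both paths avoiding the faulty nodes. The condition has probability at least $1/2$, so each node has expected load at most $6(d+1)$. By Chernoff's bound, some outcome has all loads at most $Cd$. Give the paths through each node distinct copies of it.
\end{proof}

In a \emph{weighted graph}, each vertex $v$ has a volume $\vol(v)\ge1$, and the edges at $v$ have total weight at most $2\vol(v)$. Let $\omega(X,Y)$ be the weight between $X$ and $Y$, and let $\omega(X)$ be the weight leaving $X$. The graph is a \emph{$\varphi$-expander} if $\omega(X)\ge\varphi\vol(X)$ for every $X$ with at most half of the total volume.

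\begin{lemma}\label{lem:exp}
There is a constant $C$ with the following property. Consider a $\varphi$-expander, $\varphi\le1$, of total volume $V\ge2$, with vertex volumes at most $D$. Let $F$ have maximum degree at most $\Delta\ge1$. If $B\ge C\Delta D\log V/\varphi$ and $V\ge C|V(F)|B/\varphi$, then $F$ has a model whose branch sets have volumes in $[B,2B]$.
\end{lemma}

\begin{proof}
Maintain a partition $(R,U,Y)$ of the vertices, initially with $R=U=\emptyset$. The set $U$ is the union of such a model of an induced subgraph of $F$, so $\vol(U)\le\varphi V/1000$. We keep $\omega(R,Y)\le\varphi\vol(R)/2$ and $\vol(R)\le V/100$.

If a branch set has no neighbour in $Y$, move it to $R$. If a nonempty $X\subseteq Y$ has $\vol(X)\le\vol(Y)/2$ and $\omega(X,Y\setminus X)\le\varphi\vol(X)/2$, move $X$ to $R$. Either move keeps the first inequality and leaves $\vol(R)\le0.51V$. As $\omega(R)\le\varphi\vol(R)/2+2\vol(U)$, expansion then restores the second.

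If neither move applies, balls in $Y$ grow in volume by a factor $1+\varphi/4$ until they hold half of it. So $Y$ has diameter $O(\log V/\varphi)$. Take a missing vertex of $F$. At most $\Delta$ shortest paths in $Y$ give a connected set of volume at most $B$ that is adjacent to the required branch sets. Enlarge it within $Y$ to volume in $[B,2B]$ and move it to $U$. Since $R$ never shrinks, the process ends with a model of $F$.
\end{proof}

\begin{lemma}\label{lem:root}
Let $W$ be a wall of height at least $100y$ in a graph $G$, and let $T$ be the set of left ends of its rows. If $G$ has $y$ disjoint paths from a set $Y$ to $T$, then it has a model of the $(g\times g)$-grid, $g=\lfloor y/11\rfloor$, in which every branch set of the first column meets $Y$.
\end{lemma}

\begin{proof}
The sets $X\subseteq V(W)$ joined to $T$ by $|X|$ disjoint paths of $W$ are the independent sets of a matroid. Choose $y$ disjoint paths from $Y$ to an independent set $X$, of minimum total length, and let $P$ be their union. Every vertex of $P\cap W$ is spanned by $X$, since otherwise its path could stop there. By Menger's theorem, a set $S$ of $y$ vertices separates $P\cap W$ from $T$ in $W$. Let $D$ consist of $S$ and the vertices that cannot reach $T$ in $W\setminus S$. A column avoiding $S$ meets a row avoiding $S$, and so it avoids $D$.

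Among twenty disjoint vertical strips of $5y$ columns, one contains at most $y/20$ vertices of $S$. Let $Q,Q'$ be its first and last columns that avoid $S$, and let $\Sigma$ be the part of $W$ from $Q$ to $Q'$.

Follow $P$, then the paths from $X$ to $T$, and then the rows. This gives $y$ walks to $Q$ that use each vertex at most three times. So $P\cup W$ has $y/3$ disjoint paths from the initial vertices of $P$ to $Q$. Stop them at $Q\cup Q'$ and discard those that meet $S\cap\Sigma$.

Consider the first vertex of a remaining path in $\Sigma\setminus D$. It is not on $P$, so it is entered by an edge of $W$. The other end of that edge is not in $\Sigma$, as it would otherwise be in $S$. Thus the vertex is the end of the path, and it is reached along a row from outside $\Sigma$.

At least half of the remaining paths end on the same one of $Q,Q'$, in distinct rows. Discard those whose row meets $S\cap\Sigma$. At least $(y/3-y/20)/2-y/20\ge y/11$ paths remain. The segments of their rows in $\Sigma$ and the columns of $\Sigma$ that avoid $S$ give the grid.
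\end{proof}

\subsection{Closed sets and patches}\label{sec:closed}

For the rest of this section, $\theta$ is large, $L=\lceil\log\theta\rceil$, and $G$ and $S_0$ are as in Proposition~\ref{p:spars}. We take $G$ to be a minimal subgraph satisfying~\eqref{eq:wl}, so it is connected. Put
\[
\alpha=L^{-2},\qquad\Lambda=L^{27},\qquad\sigma=L^{30}.
\]
A set $X$ is \emph{small} if $|X\cap S_0|\le2\theta/3$. In that case $|X\cap S_0|\le2\delta(X)$ by~\eqref{eq:wl}. Hence the union of two small sets with $\delta\le\theta/6$ is small.

\begin{lemma}\label{lem:min}
If $X$ is small, then $\tw(G[X])\le6\delta(X)$.
\end{lemma}

\begin{proof}
Put $d(X)=\delta(X)+|X\cap S_0|$. We claim that every set $X$ with at least two vertices splits into nonempty sets $X_1,X_2$ with $d(X_i)\le d(X)$. This is clear if $X$ spans no edge. Otherwise, by minimality, an edge inside $X$ is a boundary edge of a set $U$ for which~\eqref{eq:wl} is tight. Put $X_1=X\cap U$, $X_2=X\setminus U$, $e=e(X_1,X_2)$ and $b_i=d(X_i)-e$. Applying~\eqref{eq:wl} to $U\setminus X_1$ and to $U\cup X_2$ gives $e\le b_1$ and $e\le b_2$. Since $d(X)=b_1+b_2$, the claim follows.

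Split $X$ recursively down to single vertices. At each split, form a bag from the vertices with a neighbour outside their own part. At each leaf, take its vertex as the bag. This is a tree decomposition with bags of size at most $2d(X)\le6\delta(X)$.
\end{proof}

A small set $A$ with $\delta(A)\le\theta/6$ is \emph{closed} if $\delta(A')>\delta(A)$ for every small $A'\supsetneq A$. Its boundary edges are called \emph{tokens}. For $X\subseteq R=V(G)\setminus A$, write $\tau(X)=e(X,A)$. Then
\begin{equation}\label{eq:closed}
e(X,R\setminus X)\ge\tau(X)\quad\text{if $A\cup X$ is small.}
\end{equation}
At least one of $A\cup X$ and $A\cup(R\setminus X)$ is small, so always
\begin{equation}\label{eq:ports}
e(X,R\setminus X)\ge\min\{\tau(X),\tau(R\setminus X)\}.
\end{equation}

Let $Z$ be small with $\delta(Z)\le\theta/6$. A \emph{closure} of $Z$ is a maximal set $A'$ among the small supersets of $Z$ that minimize $\delta$. It is closed. A set of boundary edges of $Z$ is \emph{extendable} if its members are the first edges of edge-disjoint paths that end with tokens of $A'$ and have their inner vertices in $A'\setminus Z$. These paths have disjoint interiors because $G$ is subcubic. The extendable sets are the independent sets of a matroid.

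Suppose $A$ is closed and $Z=A\cup\{v\}$, where $v$ is the outer end of a token. Then $\delta(A)<\delta(A')\le\delta(Z)\le\delta(A)+1$. By Menger's theorem, the whole boundary of $Z$ is extendable. So the chosen token continues to two tokens of $A'$, and every other token continues to one. We call this \emph{splitting} the token.

A set $C$ is \emph{linked} if every partition $(C_1,C_2)$ of $C$ has $e(C_1,C_2)\ge\alpha\min\{b_1,b_2\}$, where $b_i$ counts the boundary edges of $C$ at $C_i$. Linked sets are connected. A \emph{$\rho$-patch} is a small linked set $C$ with $\rho\le\delta(C)\le\Lambda\rho$ such that $G[C]$ has no $K_\sigma$-minor.

\begin{lemma}\label{lem:patch}
There is a constant $c_1\ge30$ such that, if $g\ge1$, $\rho=gL^{c_1}$ and $C$ is a $\rho$-patch, then $\tw(G[C])\ge\rho/L^3$. Moreover, for every set $Y$ of at least $\rho/L^4$ boundary edges of $C$, the graph $G[C]$ has a model of the $(g\times g)$-grid whose first-column branch sets are incident with distinct edges of $Y$.
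\end{lemma}

\begin{proof}
Some set of $\tw(G[C])+1$ vertices separates $G[C]$ into components incident with at most half of the boundary edges each. Since $C$ is linked and $G$ is subcubic, $\tw(G[C])=\Omega(\alpha\rho)$. By Proposition~\ref{p:rats}, $G[C]$ contains a wall of height $y'=\rho/L^{c_2}$, for a constant $c_2\ge30$. Put $y=y'/L^3$ and $c_1=c_2+4$.

Suppose fewer than $y$ vertices separate the ends of $Y$ from the left ends of the rows in $G[C]$. The rows and columns avoiding these vertices lie in one component $U$, of treewidth at least $y'/2$. Lemma~\ref{lem:min} gives $\delta(U)\ge y'/12$, while $e(U,C\setminus U)\le3y$. So $U$ is incident with at least $y'/13$ boundary edges of $C$, and $C\setminus U$ with all of $Y$. This contradicts linkedness. Hence Lemma~\ref{lem:root} applies.
\end{proof}

\subsection{Routing where there are no patches}

\begin{lemma}\label{lem:route}
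Let $\rho\ge L^{30}$, $\kappa=3\Lambda\rho$ and $m\ge1$. Let $A$ be closed, with $\delta(A)\ge3mL^{11}\kappa$, and suppose that no $\rho$-patch is disjoint from $A$. Let $\mathcal B_1,\dots,\mathcal B_{2m}$ be disjoint sets of $\kappa$ tokens each. Then $G\setminus A$ has $m$ disjoint paths, the $i$-th joining the outer ends of a token in $\mathcal B_{2i-1}$ and a token in $\mathcal B_{2i}$.
\end{lemma}

\begin{proof}
Put $R=V(G)\setminus A$. We build a weighted graph $\Gamma$, route the paths in it, and lift them to $G$.

\medskip\noindent\emph{Step 1: clusters.} Every $X\subseteq R$ can be partitioned into linked sets $C$ with $\delta(C)\le\delta(X)$ and $\sum\delta(C)\le2\delta(X)$. To see this, repeatedly split a part along a cut that violates linkedness, say with $b_1\le b_2$. Neither new part has larger $\delta$, and the first has at most $3/4$ of the old value. Charge the increase of the sum, which is less than $2\alpha b_1$, equally to the $b_1$ edge-ends in the first part. Each edge-end is charged $O(L)$ times, so the total increase is at most half of the final sum.

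Partition $R$ into linked sets with $\delta\le\Lambda\rho$, called \emph{clusters}, so that $\sum\delta(C)$ is minimum. Single vertices are linked, so such partitions exist. Clusters are small, since otherwise the complement of one would contradict the closedness of $A$. By the preceding paragraph, every union $X$ of clusters satisfies
\begin{equation}\label{eq:cl}
\delta(X)\ge\min\Bigl\{\Lambda\rho,\ \tfrac12\sum_{C\subseteq X}\delta(C)\Bigr\}.
\end{equation}

\noindent\emph{Step 2: the graph $\Gamma$.} A cluster with $\delta(C)\le3\rho$ forms one \emph{group}. Divide any other cluster into $j\le\Lambda$ connected groups, each incident with between $\rho$ and $3\rho$ of its boundary edges. This is done by cutting a subcubic spanning tree.

The vertices of $\Gamma$ are the groups. The volume of a group is the number of boundary edges of its cluster at it. Each edge of $G$ between two clusters gives a \emph{real} edge of weight one. Any two groups of a cluster with $j$ groups are joined by an edge of weight $\rho/j$. We claim that
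\begin{equation}\label{eq:sse}
60\,\omega(X)\ge\max\bigl\{\tau(X),\ \min\{\Lambda\rho,\vol(X)\}\bigr\}\quad\text{if }X\subseteq V(\Gamma),\ \tau(X)\le\delta(A)/2.
\end{equation}
Put $u=\omega(X)$, and let $X^*$ be the union of the clusters with at least half of their groups in $X$. A cluster with $i$ groups on its minority side contributes at least $i\rho/2$ to $u$. Thus $\vol(X\triangle X^*)\le6u$ and $e(X^*,R\setminus X^*)\le7u$. Now~\eqref{eq:ports} gives $\tau(X)\le13u$, and so $\delta(X^*)\le26u$. By~\eqref{eq:cl}, $26u\ge\min\{\Lambda\rho,(\vol(X)-6u)/2\}$. This proves~\eqref{eq:sse}.

\medskip\noindent\emph{Step 3: hubs.} Put $s=L^{10}$ and $B=L^{14}\rho$. A \emph{hub} is a model of $K_s$ in $\Gamma$ whose branch sets have volumes in $[B,2B]$. Take a maximal family of disjoint hubs, and let $X$ be any set of vertices outside them.

By Lemma~\ref{lem:exp}, no subset of $X$ of volume more than $\Lambda\rho$ induces an $L^{-2}$-expander. Split $X$ recursively along sparse cuts until all parts have volume at most $\Lambda\rho$. Charging each cut to its smaller side shows that the total weight cut is $O(\vol(X)/L)$. Summing~\eqref{eq:sse} over the parts gives $\omega(X)\ge\vol(X)/100$.

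By the max-flow min-cut theorem, the vertices outside the hubs can therefore send their volumes to the hubs, loading each edge by at most $100$ times its weight. Contract each branch set to a sink. The flow through any vertex is $O(B)$. By Proposition~\ref{p:conf}, the branch sets can be enlarged to connected \emph{blocks} that partition $V(\Gamma)$ and have volume at most $B'=L^{16}\rho$. From now on a hub means its $s$ pairwise adjacent blocks.

\medskip\noindent\emph{Step 4: colours.} Put $q=L^3$. Besides the given sets $\mathcal B_i$, form $2mL^{11}$ further disjoint sets of $\kappa$ tokens, called \emph{dummies}. Treat the blocks independently. Each block $b$ selects at most one of its tokens, each with probability $1/(L^{23}\rho)$. Since $\tau(b)\le B'$, it selects one with probability at most $1/2$. In that case $b$ is \emph{marked}; otherwise it receives a uniformly random colour in $\{1,\dots,q\}$. With high probability, each $\mathcal B_i$ and each dummy contains a selected token.

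Consider a bipartition of the hubs, of weight $x$, and let $X$ be a side with at most half of the tokens. By~\eqref{eq:sse}, $\tau(X)\le60x$ and $x\ge sB/60$. Put $x'=x/(32q^2B')$, so that $x'=\Omega(L^2)$.

The edges at a block have weight at most $2B'$. Hence the cut contains a matching of $x/(4B')$ edges between blocks. For each colour, the expected number of these edges with both ends of that colour is at least $2x'$, and the edges are independent. The expected number of marked blocks in $X$ is $O(x'/L)$. By Chernoff's bound, the following fails with probability at most $(q+1)e^{-x'/4}$:
\begin{quote}
$(*)$ For each colour, the cut contains a matching with all ends of that colour and with at least as many edges as there are marked blocks in $X$.
\end{quote}
There are $e^{O(jL)}$ bipartitions of weight at most $j$ times the minimum. So we can fix an outcome in which $(*)$ holds for all of them. For each $\mathcal B_i$ and each dummy, fix one selected token and its marked block.

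We claim that any two disjoint sets of $a$ marked blocks are joined by $a$ disjoint paths of blocks whose inner blocks have any prescribed colour. Otherwise a set $Z$ of fewer than $a$ blocks separates them in the graph formed by the two sets and that colour. Let $a_0$ of these blocks be marked. Put a hub on the first side if one of its blocks in this graph is reachable from the first set while avoiding $Z$. The blocks of a hub are pairwise adjacent, so each side has at least $a-a_0$ marked blocks. Every edge of the prescribed colour across the cut has an end in $Z$. Thus $(*)$ gives $|Z|\ge a_0+(a-a_0)$, a contradiction.

\medskip\noindent\emph{Step 5: routing in $\Gamma$.} Play the game of Proposition~\ref{p:krv} on the dummy blocks, answering each round by paths of a new colour. This uses fewer than $q$ colours. It gives a subdivision, in the graph of blocks, of a multigraph with $2mL^{11}$ vertices, degree at most $q$ and edge expansion $\Omega(1)$.

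Give the vertices of this multigraph volume $q$. Lemma~\ref{lem:exp}, with $\varphi=\Omega(1/q)$ and branch volume $O(L^7)$, gives a model of $N_{2m}$ in it. Choose a dummy block in the branch set of each terminal. Use colour $q$ to join the blocks of $\mathcal B_1,\dots,\mathcal B_{2m}$ to the chosen blocks. Lemma~\ref{lem:net} then realizes the required pairing. We obtain $m$ disjoint paths in $\Gamma$ between the groups that carry the fixed tokens.

\medskip\noindent\emph{Step 6: lifting to $G$.} In a cluster $C$, let $Z$ be the set of ends of the real edges and tokens used by these paths. We need disjoint connected subgraphs of $G[C]$, one containing the vertices of $Z$ that belong to each path. This is trivial if $C$ is one group. Otherwise $|Z|\le2\Lambda$, and $G[C]$ has a model of $K_\sigma$ because $C$ is not a patch.

Take a separation $(X,Y)$ of $G[C]$ of minimum order such that $Z\subseteq X$ and some branch set lies in $Y\setminus X$. Put $S=X\cap Y$. Then $|S|\le2\Lambda$, and at least $\sigma-2\Lambda$ branch sets lie in $Y\setminus X$. By minimality, Proposition~\ref{p:link} applies to them and to $S$ in $G[Y]$.

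Every group meets $Y$. Otherwise $X\setminus Y$ would be incident with at least $\rho>6\Lambda/\alpha$ boundary edges of $C$. Linkedness would give $\delta(Y)\le12\Lambda/\alpha$, and Lemma~\ref{lem:min} would give $\tw(G[Y])\le72L^{29}$. This is impossible, as $G[Y]$ has a $K_{\sigma-2\Lambda}$-minor.

So each vertex of $Z$ is joined to $S$ by a path inside $X$ and inside its own group. Each group lies on at most one path of $\Gamma$. Partition $S$ accordingly and apply Proposition~\ref{p:link}.
\end{proof}

\subsection{Patchworks}

\begin{proof}[Proof of Theorem~\ref{th:patch}]
Take $\theta=w(\log2w)^{c'}$, where the constant $c'$ is so large that $\theta$ is large and $wL^{c_1+41}\le\theta/6$. We may assume that $G$ is as in Section~\ref{sec:closed}. Put $\rho_j=2^jL^{c_1}$, and let $j^*$ be least with $2^{j^*}\ge w$. If $G$ has a $\rho_{j^*}$-patch, Lemma~\ref{lem:patch} gives the $(w\times w)$-grid. So assume it has none. Suppose that, for each $j<j^*$, some $(2^j,w/2^j)$-patchwork $F_j$ is not a minor of $G$.

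Start with $A=\emptyset$ and consider the scales $j=j^*-1,\dots,0$ in turn. We only enlarge the closed set $A$. At the start of scale $j$, no $\rho_{j+1}$-patch is disjoint from $A$. Put $g=2^j$, $m=w/g$ and $\kappa=3\Lambda\rho_{j+1}$.

We try to build the pieces of $F_j$ in $G[A]$, forgetting what was built at earlier scales. A root with $d$ added edges in $F_j$ is assigned $d\kappa$ tokens whose inner ends lie in its branch set. When $A$ grows, the branch sets grow along the paths that continue their tokens. By splitting, a root with one token can obtain as many as it needs.

Suppose that $j\ge1$ and a grid is still missing. If no $\rho_j$-patch is disjoint from $A$, pass to the next scale. Otherwise let $C$ be such a patch, and let $A'$ be a closure of $A\cup C$. Since $A$ is closed, there are $\delta(A)$ edge-disjoint paths from $A$ to the complement of $A'$. At most $\Lambda\rho_j$ of them meet $C$. So some extendable set $I$ contains all but $\Lambda\rho_j$ of the old tokens.

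If $C\subseteq U\subseteq A'\setminus A$, then~\eqref{eq:closed} and Lemmata~\ref{lem:min} and~\ref{lem:patch} give
\[
e\bigl(U,V(G)\setminus(A\cup U)\bigr)\ge\delta(U)/2\ge\tw(G[C])/12\ge\rho_j/L^4.
\]
So $G\setminus A$ has that many edge-disjoint paths from $C$ to the complement of $A'$. Their last exits from $C$ form an extendable set $Y$. Lemma~\ref{lem:patch} gives a $(g\times g)$-grid in $G[C]$ rooted at $g$ edges of $Y$. Augment these $g$ edges from $I$ in the matroid, and replace $A$ by $A'$. Every new root now has a token. At most $\Lambda\rho_j+g<\kappa$ old tokens are lost, so every old root that had tokens keeps one. Split tokens to restore the required numbers.

Suppose that all grids have been built. This is automatic for $j=0$, where all pieces are single vertices. To create a single vertex, split an unassigned token and take its outer end as a new branch set. An unassigned token can always be obtained by splitting, or by closing a single vertex if $A=\emptyset$. Finally, create unassigned tokens until $\delta(A)\ge3mL^{11}\kappa$. Lemma~\ref{lem:route}, with $\rho=\rho_{j+1}$, supplies all the added edges of $F_j$. So $F_j$ is a minor of $G$, a contradiction.

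At each scale, $\delta(A)$ increases by $O(mL^{11}\kappa)\le wL^{c_1+39}$. There are at most $L$ scales. Hence $\delta$ stays below $\theta/6$, and all the closures exist.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:grid}]
Apply Theorem~\ref{th:patch} with $w=64r^2$. We may assume that the second outcome holds with $g<r$. If $g<4$, the $(r\times r)$-grid is itself a $(g,w/g)$-patchwork made of single vertices.

Otherwise put $g'=\lfloor g/4\rfloor$. The $(g\times g)$-grid contains a $(g'\times g')$-subgrid with $4g'$ paths, disjoint outside the subgrid, from its four sides to the first column. Arrange $\lceil r/g'\rceil^2$ such subgrids in a square and join neighbouring sides through these paths. This takes at most $8r^2/g'\le w/g$ added edges.
\end{proof}

\section{The main proof}\label{sec:main}

Adding isolated vertices to $H$ does not change $\an(H)$, so we may assume that $h$ is large. Put
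\[
a=\an(H),\qquad p=\lceil h\log^3h\rceil,\qquad\mu=p^2/\log^2p.
\]
The notation $o(\cdot)$ refers to $h\to\infty$.

Let $1000\le\lambda\le p$, $\ell=\lfloor\lambda^2/100\rfloor$ and $z=k+10\lambda$. A \emph{ribbon} is a rectangular wall with $z+2\lambda$ rows and $(2\ell+1)z$ columns. Its first $\lambda$ rows and its last $\lambda$ rows form its two \emph{bands}, and these rows are called \emph{lanes}. The other rows are divided into $2\ell+1$ square walls. These are alternately \emph{gaps} and \emph{cells}, beginning and ending with a gap. The \emph{core} of a cell is its central subwall of height $k$.

Folding a ribbon back and forth shows that it is a minor of a grid of side $C_0\lambda(k+p)$, for a constant $C_0$, with the left ends of its lanes in the first column.

The \emph{host} $J_\lambda$ has $N=\lceil p^2/\lambda^2\rceil$ disjoint ribbons. So it has $\Theta(p^2)$ cells and $t=N\lambda=\Theta(p^2/\lambda)$ bottom lanes. If $\lambda=p$, it is a single ribbon. If $\lambda<p$, it also has two copies of $N_t$. The terminals of one are the left ends of the top lanes, and the terminals of the other are the left ends of the bottom lanes. The host is subcubic.

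Let $J\subseteq G$ be a subdivision of $J_\lambda$. Its vertices outside the cells form two connected \emph{sides}. The bottom side consists of the bottom bands, their network, and the inner vertices of the subdivided edges leaving these bands upwards. The top side is the rest. For a set $\mathcal S$ of cells, a \emph{reserve} of $\mathcal S$ is the union of one side and all cells outside $\mathcal S$. It is connected.

The margins leave room for two reroutings, both of which return the lanes to their band.
\begin{enumerate}
\item[(R1)] Inside a cell and the adjacent part of one band, any chosen lane can be led through the core while the others pass around it. We then add the core to that lane and say that the cell is \emph{given} to it.
\item[(R2)] Suppose a cell has a cross that meets $J$ only in the cell. Using the two adjacent gaps, any two consecutive bottom lanes can be exchanged through the cross, while the other lanes pass along the two bands.
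\end{enumerate}

\begin{lemma}\label{lem:clique}
Each of the following implies that $G$ has a $K_h$-minor.
\begin{enumerate}
\item[(i)] At least $\mu$ cells have crosses that are pairwise disjoint and meet $J$ only in their own cells.
\item[(ii)] For some reserve $Y$ of a set $\mathcal S$, there are disjoint connected subgraphs $X_i$ avoiding $J\setminus Y$ and disjoint sets $\mathcal S_i\subseteq\mathcal S$ with $2\le|\mathcal S_i|\le\lambda/4$ and $\sum|\mathcal S_i|\ge\mu/3$, such that $X_i$ has a neighbour in the core of every cell of $\mathcal S_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first find a model of a simple graph $F$ on the $t$ lanes of one side, with maximum degree at most $\lambda$ and at least $\mu/9$ edges.

In case (i), use (R2) at every cross to exchange two consecutive lanes that have not yet been exchanged. This is possible because $\ell\le\binom\lambda2$. Each exchanged pair is adjacent in the preceding gap.

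In case (ii), use the lanes on the side not in $Y$. Call a lane \emph{full} if its current degree in $F$ is at least $\lambda/4$. Call a ribbon full if it has at least $\lambda/4$ full lanes. Process the sets $\mathcal S_i$ in turn, first dropping the cells of $\mathcal S_i$ in full ribbons. If any remain, give one to a non-full lane $u$, and add $X_i$ to $u$. Give each of the others to a non-full lane different from $u$ and not yet adjacent to it. Such a lane exists because the degree of $u$ stays below $\lambda/2$.

At most $32|E(F)|/\lambda^2$ ribbons become full, so at most $0.32|E(F)|$ cells are dropped. Hence $|E(F)|\ge\frac12\sum|\mathcal S_i|-0.32|E(F)|$, and $|E(F)|\ge\mu/9$.

Keep exactly $\lceil\mu/9\rceil$ edges of $F$. If $\lambda=p$, then $F$ has $p$ vertices. If $\lambda<p$, colour the lanes randomly with $10p$ colours. With probability at least $1/2$, a given edge receives a pair of distinct colours that no other edge receives. Fix a colouring in which this holds for half of the edges, and connect each colour class through the network by Lemma~\ref{lem:net}. In both cases $G$ has a minor of average degree $\Omega(\mu/p)=\Omega(h\log h)$, and hence a $K_h$-minor.
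\end{proof}

\begin{lemma}\label{lem:flat}
Suppose $H$ is not a minor of $G$, and let $Z$ be a set of at most $h+2$ vertices outside $J$. Then for some set $A_0$ of at most $a-1$ vertices, some core is a flat wall in $G\setminus A_0$ whose compass avoids $Z$.
\end{lemma}

\begin{proof}
\emph{Step 1: most cores are flat.} Take a set $\mathcal S$ of cells and a reserve $Y$ of it. Contract each core of $\mathcal S$ to a vertex, and delete the other vertices of $J\setminus Y$. Suppose there are $\mu$ disjoint paths from the contracted cores to $Y$. In a subcubic spanning tree of $Y$, we can join at least $\mu/4-1$ pairs of their ends by disjoint paths: repeatedly remove a lowest subtree containing at least two ends. Then Lemma~\ref{lem:clique}(ii) applies, a contradiction. So fewer than $\mu$ vertices and contracted cores meet all such paths.

Number the cells in binary. Apply this to both reserves of each of the $O(\log p)$ sets $\mathcal S$ defined by the value of one digit. Let $A$ consist of $Z$ and all the ordinary vertices obtained. Discard the cells whose cores were obtained, and the cells that meet $A$. Both $|A|$ and the number of discarded cells are $o(p^2)$. Now every path of $G\setminus A$ from the core of a remaining cell to $J$, with no inner vertex in $J$, ends in that cell.

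For a remaining cell $c$, let $G_c$ be induced by $c$ and the components of $G\setminus(A\cup V(J))$ that have a neighbour in its core. These graphs are disjoint, and $G_c$ meets $J$ only in $c$. By Lemma~\ref{lem:clique}(i), fewer than $\mu$ cells $c$ fail to be flat in $G_c$. Discard them. By Proposition~\ref{p:flat}, the core of each remaining cell is flat in $G_c$, and its compass $K_c$ meets $J$ only in the core. All neighbours of $K_c$ in $G\setminus A$ lie in $G_c$. So $K_c$ is also the compass in $G\setminus A$.

A vertex of $A$ \emph{sees} $c$ if it has a neighbour in $K_c$. If at most $a-1$ vertices see some remaining cell, we take them as $A_0$ and are done. So assume that each remaining cell is seen by at least $a$ vertices. We will find a model of $H$.

\medskip\noindent\emph{Step 2: few apices matter.} While some unused vertex of $A$ sees at least two unused remaining cells, use it together with as many of these cells as possible, up to $\lfloor\lambda/4\rfloor$.

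Suppose at least $\mu$ cells are used. Let $\mathcal S$ be the set of remaining cells. Every vertex of $A\cap V(J)$ lies in one of its two reserves. So for one reserve $Y$, the used vertices outside $J\setminus Y$ account for at least $\mu/2$ cells. Join each of these vertices to its cores through the compasses. Lemma~\ref{lem:clique}(ii) gives a contradiction.

Thus fewer than $\mu$ cells are used, and we discard them. Let $A'$ be the set of vertices that took $\lfloor\lambda/4\rfloor$ cells. Then $|A'|=O(\mu/\lambda)=O(t/\log^2p)$. Each vertex of $A\setminus A'$ sees at most one remaining cell; discard these cells. Also discard each cell for which the part of the bottom side used in (R1) meets $A'$. At least half of all cells remain, and only vertices of $A'$ see them.

\medskip\noindent\emph{Step 3: the planar part.} A bottom lane is \emph{usable} if it avoids $A'$ and its terminal, if any, is not discarded when Lemma~\ref{lem:net} is applied to $A'$. All but $o(t)$ lanes are usable. At least a third of the ribbons have $\ell/4\ge\lambda$ or more remaining cells. So we can choose a set $\mathcal C$ of at least $t/4$ remaining cells, each with its own usable lane in its ribbon, and leave $7h$ further usable lanes spare.

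Let $v_1,\dots,v_a$ be vertices whose deletion makes $H$ planar. Let $H_0$ be the planar graph obtained by deleting only the edges at these vertices. We claim that, for every colouring of $\mathcal C$ by $V(H)$, the graph $J\setminus A'$ has a model of $H_0$ in which each core of $\mathcal C$ lies in the branch set of its colour.

If $\lambda<p$, give each cell to its own lane and colour the lane accordingly. Assign one spare lane to each vertex of $H_0$, with that colour. Assign two spare lanes to each edge, coloured by its ends. Use Lemma~\ref{lem:net} to chain the lanes of each colour together and to join the two lanes of each edge.

If $\lambda=p$, recall that $H_0$ is a minor of a Hamiltonian planar graph with $O(h)$ vertices~\cite{RST}. Represent its vertices by usable lanes, in the order of the Hamilton cycle. Draw the edges on or inside the cycle as vertical segments below the first gap, and the other edges below the last gap. Use columns that avoid $A'$, put nested edges closer to the middle, and end each lane at its outermost edge. Then give each cell to a lane of its colour. This proves the claim.

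\medskip\noindent\emph{Step 4: the apices.} Take a maximal matching between vertices of $A'$ and cells of $\mathcal C$ that they see. Let $\mathcal C'$ be the set of unmatched cells. Then $|\mathcal C'|\ge t/5\ge p/5$, and only matched vertices see $\mathcal C'$. Put $D=\lceil3h\ln h\rceil$. We find disjoint sets $X_1,\dots,X_a$ of matched vertices, each seeing at least $D$ cells of $\mathcal C'$.

First take as singletons the vertices that see at least $D$ cells of $\mathcal C'$. Suppose $b>0$ more sets are needed. Every cell of $\mathcal C'$ is seen by at least $b$ other vertices; keep exactly $b$ such incidences per cell. Build the sets one at a time. While the current set covers fewer than $D$ cells, add an unused vertex with more than half of its incidences at cells not yet covered by this set. A set built in this way covers fewer than $2D$ cells and uses fewer than $4D$ incidences. So the unused vertices always have at least $b(|\mathcal C'|-4D)>2bD$ incidences, of which fewer than $bD$ are at covered cells. Hence the required vertex exists.

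Colour $\mathcal C'$ uniformly at random by $V(H)$. A given set $X_i$ misses a given colour with probability at most $h^{-3}$. So we can fix a colouring in which every $X_i$ sees every colour. Give colour $v_i$ to the cells matched with $X_i$, and colour the rest of $\mathcal C$ arbitrarily. Take the model of $H_0$ from Step 3. Add each compass $K_c$, for $c\in\mathcal C$, to the branch set of its colour, and add $X_i$ to the branch set of $v_i$. The branch sets remain disjoint and connected, and that of each $v_i$ is adjacent to all the others. This is a model of $H$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We first show that, for suitable $c$, every $H$-minor-free graph of treewidth at least $f(h,k)-2$ contains a subdivision of some host.

Apply Theorem~\ref{th:patch} with $w=p^2(k+p)\log^4p$. This needs treewidth $h^2(h+k)\polylog(hk)$. A $(w\times w)$-grid contains $J_p$ as a minor. Otherwise we obtain $g$, and we put
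\[
\lambda=\min\Bigl\{p,\Bigl\lfloor\frac{g}{C_0(k+p)}\Bigr\rfloor\Bigr\}.
\]
If $\lambda=p$, one $(g\times g)$-grid contains $J_p$. If $\lambda<p$, then $w/g\ge p^2\log^4p/(C_0(\lambda+1))$. For $\lambda<1000$ this exceeds $h^2$, so $H$ is a $(g,w/g)$-patchwork, a contradiction. For $\lambda\ge1000$, the host $J_\lambda$ is a minor of a patchwork with $N$ grids and $O(t\log^3p)\le w/g$ pieces and added edges. This gives the first bound in $f$.

For $k<h^{2304}$, the first bound implies the second after increasing $c$. For $k\ge h^{2304}$, Proposition~\ref{p:rats} shows that treewidth $O(h^2p(k+p)+h^{2304})=O(h^3k\log^3h)$ forces a grid minor that contains $J_p$.

Now suppose that the first two outcomes of the theorem fail. Choose a minimal set $X\subseteq V(G)$ that has at most $h+2$ neighbours outside $X$ and satisfies $\tw(G[X])\ge f(h,k)-2$. The set $V(G)$ shows that one exists. Take a subdivided host in $G[X]$, and apply Lemma~\ref{lem:flat} in $G$ with $Z$ the set of those neighbours. We obtain a set $A_0$ of at most $a-1$ vertices and a flat wall of height $k$ in $G\setminus A_0$. Its compass is connected and avoids $Z$, so it lies in $X$.

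Take a rural division of the compass, and let $D$ be an internal flap. The set $V(D)\setminus\partial D$ is a proper subset of $X$. Its neighbours lie in $\partial D\cup A_0$, which has at most $h+2$ vertices. By minimality, it induces a graph of treewidth less than $f(h,k)-2$. Taking $f$ integral, we get $\tw(D)\le f(h,k)$.
\end{proof}

\section{The lower bound}\label{sec:low}

\begin{proof}[Proof of Theorem~\ref{th:low}]
Put $m=\lfloor k/30\rfloor$. Let $T$ be the toroidal $(4m\times4m)$-grid with the edges between the last and first rows deleted in the first $3m$ columns. The first-row vertices of these columns lie on one face. They form three paths of $m$ vertices, called \emph{ports}.

Take a cubic expander with $n=\Theta(h^2)$ vertices, where $n\le h^2/40$. Replace each vertex by a copy of $T$, and each edge by an order-preserving matching between two ports, using every port once. The resulting graph $G$ has Euler genus at most $5n<(h-3)(h-4)/6$. So it has no $K_h$-minor.

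Suppose a set $Z$ has fewer than $m/4$ vertices in a copy $T$. The rows and columns of $T$ that avoid $Z$ lie in one component of $T\setminus Z$, its \emph{bulk}. The bulk misses at most $4m|Z\cap V(T)|$ vertices of $T$, and the bulks of adjacent copies are adjacent. By expansion, deleting $\varepsilon nm$ vertices, for a small constant $\varepsilon>0$, leaves a component with more than half of the vertices. Hence $\tw(G)=\Omega(h^2k)$. Moreover, if $|Z|\le h+3$, then all but $b=4m(h+3)$ vertices of $G$ lie in bulks, and these lie in one component of $G\setminus Z$.

Suppose $W$ is a flat wall of height $k$ in $G\setminus A$, where $|A|\le h$. Let $W'$ be its central subwall of height $\lfloor k/2\rfloor$. Between $W'$ and the perimeter of $W$ lie at least $k/5\ge6m$ disjoint perimeters of concentric subwalls, each of length at least $k$. Call them \emph{rings}. By Proposition~\ref{p:flat}, every path of $G\setminus A$ from $W'$ to the perimeter of $W$ meets every ring.

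Since $W'$ has more than $b$ vertices, it meets the bulk $B$ of some copy $T$. At most $3m$ rings meet the ports of $T$, and at most $16m^2/k<m$ rings lie inside $T$. So $B$ meets fewer than $4m$ rings. It therefore avoids the perimeter of $W$ and lies in the compass.

The rows of $T$ and its last $m$ columns are cycles. Those avoiding $A$ contract onto the toroidal $(3\times3)$-grid, which has a $K_5$-minor. Contracting them evenly gives a model of $K_5$ in $B$ whose branch sets have $\Omega(m^2)>b$ vertices each.

Take a rural division of the compass. Replacing each flap $D$ by a clique on $\partial D$ gives a planar graph. So some branch set lies in $D\setminus\partial D$ for some flap $D$. No ring lies in $D\setminus\partial D$, because each ring has four disjoint paths to the corners. Thus $D$ meets at most three rings. The connected graph $B\cup D$ then misses a ring, so $D$ is internal.

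Consequently $A\cup\partial D$ separates $D\setminus\partial D$ from the rings that avoid $D$. Both contain more than $b$ vertices, while $|A\cup\partial D|\le h+3$. This is a contradiction.
\end{proof}

\end{document}
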